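\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\fdeg}{\operatorname{fdeg}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Functional degrees and $p$-adic forms]{Functional degrees and $p$-adic forms: Beyond bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>d$. We prove that any $r$ forms of degree at most $d$ over $\Q_p$ have a nontrivial common zero once there are $Cr(\log 3r)^C$ variables, where $C=C(p,d)$. The dependence on $r$ is optimal up to the logarithmic factor; Wooley's bound is of order $r^{2^{d-1}}$. Consequently, every nonempty fibre of a map of functional degree at most $d$ from a finite commutative $p$-group to $B=(\Z/p^\beta\Z)^r$ has density at least $(\#B)^{-C(\log 3r)^C}$.
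\end{abstract}

\maketitle

\section{Introduction and Main Results}

\subsection{Notation and Terminology}
We fix a prime $p$ and an integer $d\geq2$. The letters $C,c$ denote positive constants that depend only on $p$ and $d$ and may change from line to line. We put $\chi(t)=\exp(2\pi it/p)$ for $t\in\F_p$, and $\EE$ denotes an average. A vector is \textbf{primitive} if it is nonzero modulo $p$.

The \textbf{rank} of a finite commutative $p$-group $A$ is $\dim A/pA$. For a map $f$ between commutative groups, put $\Delta_af(x)=f(x+a)-f(x)$. Its \textbf{functional degree} \cite{AM} satisfies $\fdeg(f)\leq d$ if and only if $\Delta_{a_0}\dotsm\Delta_{a_d}f=0$ for all $a_0,\dots,a_d$.

Let $n_p(d,r)$ be the least $n$ such that any $r$ forms over $\Q_p$ in $n$ variables, of degrees between $1$ and $d$, have a nontrivial common zero.

\subsection{Earlier Work}
The theorems of Chevalley and Warning \cite{Wa} say that, over $\F_p$, a nonempty set defined by $r$ equations of degree $d$ has density at least $p^{-dr}$. Aichinger and Moosbauer \cite{AM} carried this circle of results over to maps between finite commutative $p$-groups, and Clark and Schauz \cite{CS3} proved an Ax--Katz theorem in that generality. In these results an equation of degree $d$ modulo $p^\beta$ counts as $(p^\beta-1)/(p-1)$ equations modulo $p$. The version of Warning's second theorem in \cite{CFS} has the same feature. So they lose their force when the exponent of the target grows.

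The limit $\beta\to\infty$ is Artin's problem. Norm forms show that $n_p(d,r)>d^2r$, and Artin conjectured that $n_p(d,r)=d^2r+1$. Ax and Kochen \cite{AxK} proved this when $p$ is large in terms of $d$ and $r$, but it is false in general \cite{ArK}. For fixed $p$, Brauer \cite{Br} showed that $n_p(d,r)$ is finite. After work of Leep and Schmidt \cite{LS}, Wooley \cite{Wo} obtained
\[ n_p(d,r)\leq (rd^2)^{2^{d-1}}+1. \]
For quadratic forms, Martin's bound \cite{Ma} is $2r^2+O(1)$. For cubic forms, Schmidt's bound \cite{Sch} of order $r^3$ was recently reduced to order $r^2$ by Dietmann \cite{Di} for $p\geq5$, and by Dietmann and Wooley \cite{DW} for all $p$. The latter ask whether a linear bound holds. For diagonal forms, bounds of order $r\log r$ are known \cite{LPW}.

\subsection{The Main Theorems}
We show that the growth in $r$ is almost linear in every degree below $p$.

\begin{thm}\label{main}
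If $p>d$, then $n_p(d,r)\leq Cr(\log 3r)^C$ for all $r\geq1$.
\end{thm}

\begin{thm}\label{groups}
Let $p>d$. Let $A$ and $B$ be finite commutative $p$-groups, where $B$ has rank $r\geq1$ and exponent $p^\beta$. Let $f:A\to B$ satisfy $\fdeg(f)\leq d$, and put $m=Cr(\log3r)^C$.
\begin{itemize}
\item[a)] Every nonempty fibre of $f$ has at least $p^{-\beta m}\,\#A$ elements.
\item[b)] If $f(0)=0$ and $A$ has rank at least $m$, then $f$ has a zero outside $pA$.
\end{itemize}
\end{thm}

Group homomorphisms show that in neither part can $m$ be smaller than $r$. We do not treat the primes $p\leq d$, we do not remove the logarithmic factor, and our constants are not uniform in $p$.

Here is the main difficulty. A minimal model reduces Theorem \ref{main} to finding a nonsingular zero of a system over $\F_p$. Earlier arguments need every form in the span of the system to have rank comparable to the number of equations, and arranging this at least squares the number of equations. We assume only that no $\ell$-dimensional space of equations lies in the ideal generated by the equations of lower degree and $\sigma\ell$ further forms of lower degree. Here $\sigma$ is a power of a logarithm. Individual equations may then have very small rank. We prove that such equations are rare enough for the system to be equidistributed.

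\subsection{Plan and Sources}
Section \ref{sec.scope} deduces Theorem \ref{groups}. Section \ref{sec.red} reduces Theorem \ref{main} to Theorem \ref{smooth}, a statement over $\F_p$. Sections \ref{sec.multi} and \ref{sec.rank} develop the multilinear theory, and Section \ref{sec.diag} uses it to prove Theorem \ref{smooth}. Section \ref{sec.balls} contains a result in additive combinatorics and can be read on its own.

We rely on two deep results: the comparison of partition rank and bias by Moshkovitz and Zhu \cite{MZ}, and the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. Relative rank was introduced by Lampert and Ziegler \cite{LZ}, who compared it with relative bias under regularity hypotheses polynomial in the number of equations. Minimal models for cubic systems appear in \cite{Sch,DW}. Lemma \ref{pos} follows Lovett \cite{Lo}, and local expansions are used to bound rank in \cite{CM,MZ}. Our count of forms of small rank is an analogue of Karger's count of small cuts \cite{KS}, and Lemma \ref{krus} was suggested by Kruskal's uniqueness theorem \cite{Kr}. Section \ref{sec.balls} adapts the array argument of \cite{GGMT2}. It is close in spirit to the work of Cohen and Zakharov \cite{CZ} on moderate doubling in $\F_2^n$.

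\section{Extending the Scope: Fields and Finite Commutative Groups}\label{sec.scope}

\subsection{Finite Extensions of $\Q_p$}
Let $[K:\Q_p]=g$ and $p>d$. Restriction of scalars turns $r$ forms in $n$ variables over $K$ into $gr$ forms in $gn$ variables over $\Q_p$. So $Cr(\log 3gr)^C$ variables suffice over $K$.

\subsection{Commutative Groups of Prime Power Order}
\begin{proof}[Proof of Theorem \ref{groups}]
After translations, we may assume that $f(0)=0$ and consider the fibre over $0$. Pull $f$ back along a surjection $\Z^n\to A$, where $n$ is the rank of $A$. The pullback is a $B$-linear combination of products $\prod_i\binom{x_i}{k_i}$ with $1\leq\sum k_i\leq d$; see \cite[Thm.\ 3.1]{CS3}. Since $p>d$, its $r$ coordinates are reductions of polynomials over $\Z_p$ of degree at most $d$ without constant terms. Consider their homogeneous parts, at most $dr$ forms, and put $m_0=n_p(d,dr)$. By Theorem \ref{main} we may arrange that $m_0\leq m$.

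If $n\geq m_0$, these forms have a primitive zero. This gives b).

For a), let $Z\subset(\Z/p^\beta\Z)^n$ be the zero set of the forms modulo $p^\beta$. For every $n\times m_0$ matrix $M$ over $\Z/p^\beta\Z$ there is a primitive $t\in(\Z/p^\beta\Z)^{m_0}$ with $Mt\in Z$. For fixed primitive $t$ and uniformly random $M$, the vector $Mt$ is uniform. By the union bound, $Z$ has density at least $p^{-\beta m_0}$.
\end{proof}

\section{Reduction to Semistable Systems}\label{sec.red}

\subsection{Semistable Systems}
Consider a polynomial ring over $\F_p$ whose variables have positive integer weights. A \textbf{homogeneous system} $F$ consists of finite-dimensional spaces $F_1,\dots,F_d$, with a linear map from $F_j$ to the forms of weighted degree $j$. It is \textbf{$\sigma$-semistable} if no nonzero subspace $\Lambda\subset F_j$ maps into an ideal generated by $F_1,\dots,F_{j-1}$ and at most $\sigma\dim\Lambda$ forms of degrees between $1$ and $j-1$. A zero of $F$ is \textbf{nonsingular} if the differentials of a basis of $\bigoplus F_j$ are independent there.

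\begin{thm}\label{smooth}
Let $p>d$. There is a constant $C_1\geq 2$ with the following property. Let $N\geq3$, and let $F$ be a $\sigma$-semistable system in at most $N$ variables $x_1,x_2,\dots$ of weight one. If $F_1=0$ and $\sigma\geq C_1(\log N)^{C_1}$, then $F$ has a nonsingular zero over $\F_p$ with $x_1\neq0$.
\end{thm}

We prove this in Section \ref{sec.diag}. In the rest of this section, $p>d$, the integer $n$ is larger than a constant, and
\[ \sigma=d\,\bigl\lceil C_1(5\log n)^{C_1}\bigr\rceil\leq n. \]

\begin{lemma}\label{weights}
Let $F$ be a $\sigma$-semistable system of total dimension at most $n$, with $F_1=0$. Suppose its variables are $x_1,\dots,x_n$ of weight one and $y_1,\dots,y_s$ of weights $e_1,\dots,e_s\in[2,d]$, where $s\leq n$. Then $F$ has a nonsingular zero with $x_1\neq0$.
\end{lemma}

\begin{proof}
Put $M=(2d+1)n^3$. Let $\varphi$ fix the $x_i$ and send $y_j$ to $\sum_{b=1}^Mu_{jb}v_{jb}^{e_j-1}$, with new variables of weight one. There are now at most $n^5$ variables. By the chain rule and Theorem \ref{smooth}, it suffices to show that $\varphi F$ is $(\sigma/d)$-semistable.

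Suppose not. Then there are a subspace $\Lambda\subset F_e$ of dimension $\ell\geq 1$ and at most $\sigma\ell/d$ forms $h$ of degrees in $[1,e-1]$ such that
\[ \varphi\lambda\equiv\sum_hA_{\lambda h}h\pmod{\varphi F_2,\dots,\varphi F_{e-1}} \]
for $\lambda$ in a basis of $\Lambda$. Here the $A_{\lambda h}$ are forms of positive degree. Restrict the forms $h$ and $A_{\lambda h}$, at most $2n^3$ in all, to $x=u=0$. By Warning's second theorem, their zeros $v$ have density at least $p^{-2dn^3}>sp^{-M}$. So there is a zero $z$ all of whose blocks $(z_{jb})_b$ are nonzero.

Choose $c_{jb}\in\F_p$ with $\sum_bc_{jb}z_{jb}^{e_j-1}=1$. Let $\psi$ fix the $x_i$, send $v$ to $z$, and send $u_{jb}$ to $c_{jb}y_j$. Then $\psi\varphi$ is the identity, and $\psi h$ and $\psi A_{\lambda h}$ have no constant terms. Apply $\psi$ to the congruence and take components of degree $e$. This puts $\Lambda$ in the ideal generated by $F_2,\dots,F_{e-1}$ and the components of the $\psi h$ of degrees $1,\dots,e-1$. There are at most $\sigma\ell$ such components, a contradiction.
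\end{proof}

\subsection{The Proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\Omega=\sigma+1$. We show that $n$ variables suffice if $n\geq2d\Omega^{d-1}r$, which implies the theorem. Let $f_1,\dots,f_r$ be forms in $S=\Z_p[t_1,\dots,t_n]$ of degrees in $[1,d]$, and let $k\geq1$.

Consider graded $S$-subalgebras $R$ of $\Q_p[t_1,\dots,t_n]$ generated by finitely many forms of degrees in $[1,d]$. Put $D_1=S_1$, and $D_e=\sum_{0<i<e}R_iR_{e-i}$ for $e\geq2$. The modules $Q_e=R_e/D_e$ are finite. The \textbf{cost} of $R$ is $\sum_{e=1}^d\Omega^e\len Q_e$. Choose $R$ of least cost among those containing all $f_i/p^k$. Comparison with $S[f_1/p^k,\dots,f_r/p^k]$ shows that its cost is at most $\Omega^drk$.

Choose a basis $x_1,\dots,x_n$ of $R_1$ such that the $p^{a_i}x_i$ form a basis of $S_1$, with $0\leq a_1\leq\dots\leq a_n$. Then
\begin{equation}\label{a1}
a_1\leq\Omega^{d-1}rk/n\leq k/(2d).
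\end{equation}
Decompose each $Q_e$ with $e\geq2$ into nontrivial cyclic modules. Lift their generators to elements $y_1,\dots,y_s$ of $R$, and let $p^{k_j}$ be the order of the $j$th generator. The $x_i$ and $y_j$ generate $R$, and
\begin{equation}\label{rel}
p^{k_j}y_j=B_j(x,y).
\end{equation}
Here $B_j$ is a weighted form over $\Z_p$, of degree $\deg y_j$, that involves only variables of smaller weight. Let $\overline B$ be the homogeneous system with basis the reductions of the $B_j$.

We claim that $\overline B$ is $\sigma$-semistable. Suppose that $\Lambda\subset\overline B_e$ has dimension $\ell\geq1$ and lies in the ideal generated by the lower relations and at most $\sigma\ell$ forms of lower degree. Lift these forms to elements $h\in R$, and let $R'$ be obtained by adjoining all $h/p$.

For $(\lambda_j)$ lifting an element of $\Lambda$, the form $\sum\lambda_jB_j$ is a sum of multiples of lower relations, multiples of the $h$, and $p$ times a form in variables of weight less than $e$. Each lower relation takes its value in $pR$, by \eqref{rel}. Hence $\sum\lambda_jp^{k_j-1}y_j\in D'_e$. These elements span a subspace of dimension $\ell$ in the $p$-torsion of $Q_e$. Since $R'_e=R_e+D'_e$, we get $\len Q'_e\leq\len Q_e-\ell$. In every other degree, the length increases by at most the number of $h$ of that degree. So the cost changes by at most $-\Omega^e\ell+\Omega^{e-1}\sigma\ell<0$. This proves the claim.

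The space $\overline B_e$ lies in the ideal of all variables of weight less than $e$. Hence $\sigma\dim\overline B_e\leq n+\sum_{i<e}\dim\overline B_i$. As $\sigma\geq2d$, induction gives $\dim\overline B_e\leq n/d$, so $s\leq n$.

By Lemma \ref{weights} and Hensel's lemma, the equations \eqref{rel} have a solution in $\Z_p^{n+s}$ with $x_1$ a unit. Its $x$-coordinates determine a point $t\in\Q_p^n$. By induction on the degree, its other coordinates are the values $y_j(t)$. So all elements of $R$ are integral at $t$. Thus $t\in\Z_p^n$ and $p^k\mid f_i(t)$ for all $i$, while $t\notin p^{a_1+1}\Z_p^n$. Dividing $t$ by a power of $p$ and using \eqref{a1}, we obtain a primitive zero modulo $p^{\lceil k/2\rceil}$. Let $k\to\infty$ and use compactness.
\end{proof}

\section{Systems of Multilinear Forms}\label{sec.multi}

In Sections \ref{sec.multi}, \ref{sec.rank} and \ref{sec.balls}, the prime $p$ is arbitrary.

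\subsection{Rank, Regularity and Bias}
Let $E$ be a finite set of \textbf{slots}, with a finite-dimensional $\F_p$-space $V_i$ for each $i\in E$. For $I\subset E$, let $M_I$ be the space of multilinear forms on $\prod_{i\in I}V_i$. Its elements have \textbf{type} $I$, and $M_\emptyset=\F_p$. We make $\mathcal A_E=\bigoplus_IM_I$ a commutative local algebra by declaring the product of forms of overlapping types to be zero.

A \textbf{system} $G$ on $E$ consists of finite-dimensional spaces $G_I$, for $\emptyset\neq I\subset E$, with linear maps $G_I\to M_I$. These maps need not be injective, and we suppress them from the notation. Any list of forms defines a system. The \textbf{types} of $G$ are the $I$ with $G_I\neq0$, and its \textbf{order} is the largest size of a type. We use the following notation:
\begin{itemize}
\item $|G|=\sum_I\dim G_I$, and $\langle G\rangle$ is the ideal generated by $G$;
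\item $G|_I$ and $G_{<I}$ consist of the $G_J$ with $J\subset I$ and with $J\subsetneq I$, respectively.
\end{itemize}

A system $H$ \textbf{kills} $T\in M_I$ \textbf{modulo} $G$ if $T\in\langle(G\oplus H)_{<I}\rangle$, and it kills a subspace if it kills every element. The \textbf{rank} $\rk_G(T)$ is the least possible $|H|$. Equivalently, it is the least number of products of two forms of nonempty types whose sum is congruent to $T$ modulo $\langle G_{<I}\rangle$. Rank is subadditive. If $|I|\geq2$, it is at most $\dim V_i$ for each $i\in I$. Nonzero linear forms have rank $\infty$. The rank $\rk_0$ modulo the zero system is the partition rank.

A subspace $\Lambda\subset G_I$ is \textbf{$\tau$-unstable} if it is killed modulo $G$ by at most $\tau\dim\Lambda$ forms. We call $G$ \textbf{$\tau$-regular} if it has no nonzero $\tau$-unstable subspace. Subsystems of $\tau$-regular systems are $\tau$-regular.

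In general, choose in each $G_I$ a $\tau$-unstable subspace of largest dimension. The sum of these dimensions is the \textbf{defect} $\df_\tau(G)$. By maximality, any complements of these subspaces form a $\tau$-regular subsystem, of codimension $\df_\tau(G)$. We call passing to it \textbf{pruning}. When $G$ is given as a direct sum, we choose the pruned system to be a direct sum of subsystems of the summands.

Put
\[ \nu_G=p^{|G|}\one_{G=0}=\sum_{\gamma\in\bigoplus G_I}\chi(\gamma),\qquad b_G(T)=\EE\,\chi(T)\nu_{G_{<I}}\quad(T\in M_I). \]
We call $b_G(T)$ the \textbf{bias} of $T$. It depends only on $T$ modulo $\langle G_{<I}\rangle$. The theorem of Moshkovitz and Zhu \cite[Thm.\ 1]{MZ} says that for forms in at most $d+1$ slots and $\rho\geq1$,
\begin{equation}\label{MZ}
b_0(T)\geq p^{-\rho}\ \Longrightarrow\ \rk_0(T)\leq C\rho\log(2+\rho).
\end{equation}
Chen and Ye \cite{CY} have removed the logarithm, but we do not need this.

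\subsection{Two Preparatory Lemmas}
\begin{lemma}\label{pos}
Let $k$ be a slot, and let $f$ be a sum of forms whose types contain $k$. Let $\phi$ be a function independent of $x_k$, and let $T,R\in M_I$.
\begin{itemize}
\item[a)] If $|\phi|\leq1$, then $|\EE\,\phi\chi(f)\nu_G|\leq\EE\,\chi(f)\nu_G$. If $\phi\geq0$, then $0\leq\EE\,\phi\chi(f)\nu_G\leq\EE\,\phi\nu_G$.
\item[b)] If all types of $H$ contain $k$, then $\EE\,\chi(f)\nu_G\leq\EE\,\chi(f)\nu_{G\oplus H}$.
\item[c)] For every $H$ we have $1\leq\EE\,\nu_G\leq\EE\,\nu_{G\oplus H}$ and $b_G(T)\leq b_{G\oplus H}(T)\leq p^{|H|}b_G(T)$.
\item[d)] We have $b_G(T+R)\geq p^{-\rk_G(R)}b_G(T)$ and $b_G(R)\geq p^{-\rk_G(R)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $G=G'\oplus G''$, where $G''$ collects the types containing $k$. Then
\[ \EE_{x_k}\chi(f)\nu_G=\nu_{G'}\cdot\#\{\gamma\in G'': f+\gamma\text{ vanishes identically in }x_k\}. \]
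The set on the right is empty or a coset of the corresponding set for $f=0$. This gives a) and b).

The lower bounds in c) follow from b), by adding one type at a time. For the upper bound, expand $\nu_{H_{<I}}$ into characters $\chi(\eta)$. For each slot in turn, a) lets us delete the components of $\eta$ that miss this slot. No component survives.

If $H$ kills $R$, then $b_G(T)\leq b_{G\oplus H}(T)=b_{G\oplus H}(T+R)\leq p^{|H|}b_G(T+R)$. This gives d), using $b_G(0)\geq1$ for the second part.
\end{proof}

\begin{lemma}\label{reg}
Let $\sigma\geq1$ and $0<\eps\leq1$. Put $\Omega=4\sigma/\eps$ and $\omega(Q)=\sum_I\Omega^{|I|}\dim Q_I$. Let $G$ be $\tau$-regular with $\tau\geq4\sigma$, and let $Q^0$ be a system with $Q^0_E=0$. Then there is a system $Q=Q'\oplus Q''$ with $Q_E=0$ and
\[ Q'\subset Q^0\subset\langle G\oplus Q\rangle,\qquad \omega(Q'')\leq\eps\,\omega(Q^0),\qquad \df_\sigma(G\oplus Q)\leq2^{|E|+3}\omega(Q^0)/\tau. \]
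\end{lemma}

\begin{proof}
Start with $Q=Q^0$. Suppose that a nonzero $\sigma$-unstable $\Lambda\subset G_I\oplus Q_I$ projects onto a subspace of $Q_I$ of dimension at least $\frac12\dim\Lambda$. Replace $Q_I$ by a complement of this projection, chosen as a sum of a subspace of $Q^0_I$ and a subspace of the forms added earlier. Then add the forms that kill $\Lambda$.

The ideal $\langle G\oplus Q\rangle$ does not shrink, and the weight added is at most $\eps/2$ times the weight removed. So the process stops, and the total weight added is at most $\eps\,\omega(Q^0)$.

At the end, a $\sigma$-unstable subspace of dimension $\ell\geq1$ meets $G_I$ in dimension greater than $\ell/2$. This intersection is killed modulo $G$ by $\sigma\ell+|Q|$ forms. Hence $\tau\ell/2<\sigma\ell+|Q|$, and $\ell<4|Q|/\tau\leq8\,\omega(Q^0)/\tau$.
\end{proof}

\section{Rank and Bias on Regular Systems}\label{sec.rank}

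\subsection{The Statement}
From now on, $N$ is larger than a constant. Systems live on at most $2d$ slots, each of dimension at most $N$. A quantity is \textbf{moderate} if it is at most $(\log N)^C$. The letter $L$ denotes a moderate quantity, at least $1$, that may change from line to line. \textbf{Sufficiently regular} means $\tau$-regular for a suitable moderate $\tau$. This $\tau$ may depend on the moderate parameters in the statement at hand.

\begin{thm}\label{ABC}
Let $1\leq e\leq d$, and let $G$ be a sufficiently regular system on a set $E_0$ of $e$ slots.
\begin{itemize}
\item[$(\mathrm A_e)$] If $T\in M_{E_0}$ and $b_G(T)\geq p^{-\rho}$ with $\rho\geq1$, then $\rk_G(T)\leq L\rho$.
\item[$(\mathrm B_e)$] The same holds for $T\in M_E$, where $E\supsetneq E_0$ and $|E|\leq d+1$. The extra slots may have any dimension.
\item[$(\mathrm C_e)$] Given a moderate $K\geq 1$, we have $\#\{\gamma\in G_{E_0}:\rk_G(\gamma)\leq\rho\}\leq p^{\rho/K}$ for all $\rho\geq0$.
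\end{itemize}
\end{thm}

The proof is by induction on $e$. Call $k\geq0$ \textbf{good} if $(\mathrm A_j)$ and $(\mathrm C_j)$ hold for all $j\leq k$.

Let $G$ be sufficiently regular and of good order, and let $0<\theta\leq1$ with $1/\theta$ moderate. Nonzero elements of $G$ have rank greater than $\tau$. So $(\mathrm C)$ with $K=2/\theta$ gives the first of the following bounds. The second follows from the first, with $\theta/L$ in place of $\theta$, and $(\mathrm A)$:
\begin{equation}\label{sum}
\sum_{0\neq\gamma\in G_I}p^{-\theta\rk_G(\gamma)}\leq\frac1N,\qquad\sum_{0\neq\gamma\in G_I}b_G(\gamma)^\theta\leq\frac1N.
\end{equation}
If $T\in M_I$ and $\mu_0\in G_I$ minimizes $\rk_G(T+\mu_0)$, then $\rk_G(\mu-\mu_0)\leq2\rk_G(T+\mu)$ for all $\mu\in G_I$. So \eqref{sum} also gives
\begin{equation}\label{coset}
\sum_{\mu\in G_I}p^{-\theta\rk_G(T+\mu)}\leq2p^{-\theta\rk_G(T+\mu_0)/2}.
\end{equation}

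\subsection{Tools for Systems of Good Order}
When a type $J$ of $G$ has been singled out, $G^-$ denotes $G$ with $G_J$ deleted.

\begin{lemma}\label{marg}
Let $G$ be sufficiently regular and of good order.
\begin{itemize}
\item[a)] $\EE\,\nu_G\leq C$.
\item[b)] If no type of $G$ contains $I$, then $\EE\,\chi(f)\nu_G\leq Cb_G(f)^c$ for $f\in M_I$.
\item[c)] If $J$ is a maximal type of $G$, then $\sum_{\gamma\in G_J}\bigl(\EE\,\chi(\gamma)\nu_{G^-}\bigr)^{1/2}\leq C$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the number of types, which is bounded. Part c) follows from a) and b) for $G^-$, together with \eqref{sum}. Expanding $\nu_{G_J}$ shows that c) implies a).

Part b) is clear if all types lie in $I$. Otherwise choose a maximal type $J\not\subset I$. Then
\[ \EE\,\chi(f)\nu_G=\sum_{\gamma\in G_J}\EE\,\chi(f+\gamma)\nu_{G^-}. \]
Apply Lemma \ref{pos}\,a with a slot in $I\setminus J$, and again with a slot in $J\setminus I$. Each term is at most $\EE\,\chi(f)\nu_{G^-}$ and at most $\EE\,\chi(\gamma)\nu_{G^-}$ in absolute value. Take the geometric mean, and use c) and induction.
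\end{proof}

In particular $b_G(T)\leq C$. So whenever $(\mathrm A_{|I|})$ is known and $G_{<I}$ is sufficiently regular of good order, we have
\begin{equation}\label{bias}
b_G(T)\leq Cp^{-\rk_G(T)/L}\qquad(T\in M_I).
\end{equation}

\begin{lemma}\label{coef}
Let $G\oplus B$ be sufficiently regular and of good order, with all types proper subsets of $E$. Suppose that $B$ has a single type $I$, with basis $B_1,\dots,B_t$. For $D_1,\dots,D_t\in M_{E\setminus I}$ put
\[ T=\sum_jB_jD_j,\qquad\widehat T=\sum_ju_jD_j, \]
where $u\in\F_p^t$ is a new slot. Then $b_G(T)\leq Cb_G(\widehat T)^c$.
\end{lemma}

\begin{proof}
We remove types of $G$ in three stages. Each time we bound the terms of a sum in two ways, take the geometric mean, and apply Lemma \ref{marg}\,c.

First let $J$ be a maximal type strictly containing $I$. Then $b_G(T)=\sum_{\gamma\in G_J}\EE\,\chi(T+\gamma)\nu_{G^-}$. By Lemma \ref{pos}\,a with a slot outside $J$, each term is at most $b_{G^-}(T)$. By Lemma \ref{pos}\,b with a slot in $I$, it is also at most
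\[ \EE\,\chi(T+\gamma)\nu_{G^-\oplus B}=\EE\,\chi(\gamma)\nu_{G^-\oplus B}. \]
Hence $b_G(T)\leq Cb_{G^-}(T)^{1/2}$. So we may assume that no type strictly contains $I$.

Next let $G^-$ be $G$ without type $I$, and put $D=(D_1,\dots,D_t)$. Then
\[ b_G(T)=\sum_{a\in\F_p^t}\sum_{\gamma\in G_I}\EE\,\one_{D=a}\,\chi(a\cdot B+\gamma)\nu_{G^-}. \]
By Lemma \ref{pos}\,a with a slot in $I$, each term is at most $\EE\,\chi(a\cdot B+\gamma)\nu_{G^-}$ and at most $\EE\,\one_{D=a}\nu_{G^-}$. The latter is largest when $a=0$, since in any slot outside $I$ it counts the solutions of a linear system. Hence $b_G(T)\leq C(\EE\,\one_{D=0}\nu_{G^-})^{1/2}$.

Finally, let $G$ denote the remaining system, and let $J$ be a maximal type that meets $I$. Using a slot in $J\cap I$, we see that $\EE\,\one_{D=0}\chi(\gamma)\nu_{G^-}$ is at most $\EE\,\one_{D=0}\nu_{G^-}$ and at most $\EE\,\chi(\gamma)\nu_{G^-}$. So $J$ can be removed at the cost of a constant and a square root. After all such types are removed, what remains is $\EE\,\one_{D=0}\nu_{G|_{E\setminus I}}=b_G(\widehat T)$.
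\end{proof}

\begin{cor}\label{elim}
Assume $(\mathrm B_j)$ for $j<e$. Let $E_0\subset E$ with $|E_0|=e$ and $|E|\leq d+1$. Let $G\oplus Q$ be a sufficiently regular system of good order on $E_0$, with $G_E=0$ and $Q_{E_0}=0$. Let $T\in M_E$ satisfy $b_G(T)\geq p^{-\rho}$ with $\rho\geq1$.
\begin{itemize}
\item[a)] If $Q=B$ has a single type $I$ and $T\equiv\sum_jB_jD_j$ modulo $\langle G\rangle$, then $\sum_ju_jD_j$ has rank at most $L\rho$ modulo $G|_{E_0\setminus I}$.
\item[b)] If $T\in\langle G\oplus Q\rangle$, then $\rk_G(T)\leq L\rho$.
\end{itemize}
\end{cor}

\begin{proof}
Part a) follows from Lemma \ref{coef} and $(\mathrm B_{e-|I|})$.

For b), write $Q=B\oplus Q^-$, where $B$ has a single type. By Lemma \ref{pos}\,c we can apply a) with $G\oplus Q^-$ in place of $G$. Substituting $u_j=B_j$ gives $T=T_1+R$, with $T_1\in\langle G\oplus Q^-\rangle$ and $\rk_0(R)\leq L\rho$. By Lemma \ref{pos}\,d, $b_G(T_1)\geq p^{-L\rho}$. Now use induction on the number of types of $Q$.
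\end{proof}

Let $G$ be a system on $E=E'\sqcup E''$, and let $a\in\prod_{i\in E'}V_i$. Substituting $a$ gives the \textbf{derived system} $G^a$ on $E''$, with $G^a_J=\bigoplus_{I\subset E'}G_{I\cup J}$.

\begin{lemma}\label{tail}
Let $\sigma\geq1$ be moderate, and let $G$ be sufficiently regular and of good order. Then
\[ \EE_a\,\nu_{G|_{E'}}(a)\,p^{2\df_\sigma(G^a)}\leq C. \]
\end{lemma}

\begin{proof}
List the subsets of $E'$ in order of nondecreasing size. Let $I\subset E'$, let $\emptyset\neq J\subset E''$, and let $\gamma\in G_{I\cup J}$. Define $\rho_a(\gamma)$ to be the least rank modulo $G^a$ of $(\gamma+\mu)(a,\cdot)$, where $\mu$ ranges over $\bigoplus_{I'\text{ before }I}G_{I'\cup J}$.

Let $S$ be the subsystem of $G$ with the types $I'\cup J'$ for which $J'\subsetneq J$, or $J'=J$ and $I'$ comes before $I$. It contains $G_{<I\cup J}$, and none of its types contains $I\cup J$. Expand the relations with $J'=J$ into characters. Lemma \ref{pos}\,d, Lemma \ref{marg}\,b and \eqref{bias} give
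\begin{equation}\label{rho}
\EE_a\,\nu_{G|_{E'}}(a)p^{-\rho_a(\gamma)}\leq\EE\,\chi(\gamma)\nu_S\leq Cp^{-\rk_G(\gamma)/L}.
\end{equation}
Fix this $L$, and put $m=2^{|E|}$.

Suppose that $\delta=\df_\sigma(G^a)>0$. Some $G^a_J$ has a $\sigma$-unstable subspace of dimension $\ell\geq\delta/m$. Filter it by the last nonzero component. This gives an $I$ and a subspace of $G_{I\cup J}$ of dimension at least $\ell/m$ on which $\rho_a\leq\sigma\ell$. By $(\mathrm C)$ with $K=2Lm(\sigma+2m)$, this subspace contains a $\gamma$ with $\rk_G(\gamma)\geq2L(\sigma+2m)\ell$. This rank is finite: otherwise $\gamma$ would be a nonzero linear form and $\rho_a(\gamma)=\infty$. Hence, in all cases,
\[ p^{2\delta}\leq1+\sum_{I,J}\ \sum_{0\neq\gamma\in G_{I\cup J}}p^{\rk_G(\gamma)/(2L)-\rho_a(\gamma)}, \]
where only $\gamma$ of finite rank are included. Average over $a$ and use Lemma \ref{marg}\,a, \eqref{rho} and \eqref{sum}.
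\end{proof}

We now assume Theorem \ref{ABC} for fewer than $e$ slots. We prove $(\mathrm A_e)$, and then $(\mathrm B_e)$ for systems of good order. The latter includes the case $G_{E_0}=0$, which we use to prove $(\mathrm C_e)$. At that point $e$ is good, so $(\mathrm B_e)$ holds in general. In the three proofs, $\sigma$ is a moderate number such that Corollary \ref{elim} applies to $\sigma$-regular systems.

\subsection{The Proof of $(\mathrm A_e)$}
The case $e=1$ is clear. Let $e\geq2$. We may assume that $G_{E_0}=0$. Let $Q^0$ kill $T$, with $|Q^0|=t=\rk_G(T)$. Lemma \ref{reg} with $\eps=1$ gives a system $Q$ with
\[ T\in\langle G\oplus Q\rangle,\qquad\delta:=\df_\sigma(G\oplus Q)\leq2^{e+3}(4\sigma)^et/\tau. \]
Prune $G\oplus Q$ to $G^\flat\oplus Q^\flat$. Then $T=T_1+R$, with $T_1\in\langle G^\flat\oplus Q^\flat\rangle$ and $\rk_0(R)\leq\delta$. By Lemma \ref{pos}, $b_{G^\flat}(T_1)\geq p^{-\rho-2\delta}$. So Corollary \ref{elim}\,b gives $t\leq\delta+L(\rho+2\delta)$. For a large enough moderate $\tau$ we have $\delta\leq t/(6L)$, and then $t\leq2L\rho$. \qed

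\subsection{The Proof of $(\mathrm B_e)$ for Systems of Good Order}
We may assume that $\rho\leq N$, since $\rk_G(T)\leq N$. Write $w$ for the variables in $E\setminus E_0$, and $T_w\in M_{E_0}$ for the specialization of $T$.

\smallskip\noindent\textbf{Step 1: Many $T_w$ have small rank.}
We have $b_G(T)=\EE_w\sum_{\mu\in G_{E_0}}b_G(T_w+\mu)$. By \eqref{bias} and \eqref{coset}, there are a number $\rho_1\leq L\rho$ and a set $\mathcal W$ of density at least $p^{-\rho_1}$ with the following property. For $w\in\mathcal W$, the form $T_w$ is congruent modulo $\langle G\rangle$ to a sum of at most $\rho_1$ products. Let $H_w$ be the list of all factors in these products.

\smallskip\noindent\textbf{Step 2: A base point.}
Add a copy of each slot in $E_0$. Give every type obtained from $I$ by replacing some slots with their copies a copy of $G_I$. This doubled system is as regular as $G$. Its derived system at a point $a$ of the copied slots is $G\oplus P$, where $P$ consists of the forms $\gamma(a_{I\setminus J},x_J)$ with $\gamma\in G_I$ and $\emptyset\neq J\subsetneq I$. Put $\delta(a)=\df_\sigma(G\oplus P)$.

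Let $\pi(a)$ be the density of the set of $w\in\mathcal W$ with $H_w(a)=0$. Lemma \ref{pos}\,c gives $\EE\,\nu_G\pi\geq p^{-3\rho_1}$, and Lemma \ref{tail} gives $\EE\,\nu_Gp^{\delta}\leq C$. So there is a zero $a$ of $G$ with $\pi(a)\geq p^{\delta(a)-3\rho_1}/C$. Fix it. Then $\delta=\delta(a)\leq L\rho$ and $\pi(a)\geq p^{-L\rho}$.

\smallskip\noindent\textbf{Step 3: Expansion at $a$.}
Number the slots of $E_0$ as $1,\dots,e$. For a slot $i$, the part of $G\oplus P$ of type $\{i\}$ is $\bigoplus_{I\ni i}G_I$, and pruning makes its map to $V_i^*$ injective. Intersect each $G_I$ with these pruned spaces, for all $i\in I$. This gives a subsystem $G^\circ\subset G$ of codimension $\delta'\leq2^e\delta$ such that
\begin{equation}\label{inj}
\bigoplus_{I\ni i}G^\circ_I\longrightarrow V_i^*,\qquad\gamma\longmapsto\gamma(a_{I\setminus\{i\}},\cdot)
\end{equation}
is injective for every $i$.

Put $\mathcal A=\mathcal A_{E_0}$, with maximal ideal $\mathfrak m$, and put $\mathfrak P=\langle G\oplus P\rangle\subset\mathfrak m$. Multilinear forms can be evaluated at elements of the $V_i\otimes\mathcal A$. Let $v_i\in V_i\otimes M_{\{i\}}$ be the tautological element, so that $f(v)=f$ for every form $f$. Since $G(a)=0$, we have $\gamma(a+v)\in\mathfrak P$ for all $\gamma\in G$.

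We construct successively
\[ X_i\in a_i+v_i+V_i\otimes\mathfrak P\qquad\text{with}\qquad G^\circ(X)=0. \]
Suppose that $X_1,\dots,X_{i-1}$ are given. The relations of $G^\circ$ whose largest slot is $i$ are $\mathcal A$-linear equations in $X_i$. By \eqref{inj}, they are independent modulo $\mathfrak m$, so their coefficient matrix has a right inverse over $\mathcal A$. Their values at $a_i+v_i$ lie in $\mathfrak P$. So they can be solved by a correction in $V_i\otimes\mathfrak P$.

Let $\widetilde T_w$ be the component of $T_w(X)$ of type $E_0$. This defines a form $\widetilde T\in M_E$, and $T-\widetilde T\in\langle G\oplus P\rangle$.

Now let $w\in\mathcal W$ with $H_w(a)=0$. Modulo $\langle G^\circ\rangle$, the form $T_w$ is a sum of at most $\rho_1$ products $fg$ with $f(a)=g(a)=0$, and $\delta'$ terms $\gamma h$. Here $\gamma$ runs through a fixed basis of a complement of $G^\circ$ in $G$. The type $E_0$ component of a product of two elements of $\mathfrak m$ has partition rank at most $2^e$. This applies to $f(X)g(X)$ and to $\gamma(X)(h(X)-h(a))$.

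Let $\Gamma$ be the list of the type $E_0$ components of the $\delta'$ elements $\gamma(X)$. We have shown that $\widetilde T_w$ differs from an element of the span of $\Gamma$ by a form of partition rank at most $2^e(\rho_1+\delta')$. Hence, by Lemma \ref{pos},
\[ b_0(\widetilde T)\geq p^{-\delta'}b_\Gamma(\widetilde T)\geq p^{-\delta'}\pi(a)\,p^{-2^e(\rho_1+\delta')}\geq p^{-L\rho}. \]
By \eqref{MZ}, $\rk_0(\widetilde T)\leq L\rho$.

\smallskip\noindent\textbf{Step 4: Removing $P$.}
Prune $G\oplus P$ to $G^\flat\oplus P^\flat$. By Step 3, $T=T_1+R$ with $T_1\in\langle G^\flat\oplus P^\flat\rangle$ and $\rk_0(R)\leq L\rho$. Lemma \ref{pos} gives $b_{G^\flat}(T_1)\geq p^{-L\rho}$. Corollary \ref{elim}\,b now gives $\rk_G(T)\leq L\rho$. \qed

\subsection{The Proof of $(\mathrm C_e)$}
The case $e=1$ is clear, so let $e\geq2$ and write $E=E_0$. Statement $(\mathrm B_e)$ excludes a space $V\subset G_E$ with many elements of rank much smaller than $\dim V$. We have to exclude ranks somewhat larger than $\dim V$. We do so by enlarging $V$ in a way that lowers the ratio of rank to dimension.

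Given a slot $i$ and an integer $M$, replace $V_i$ by $V_i^M$. Write $x^{(j)}$ for the point with the $j$th component in slot $i$. For $\gamma=(\gamma_1,\dots,\gamma_M)$ with entries of a common type containing $i$, put $\widetilde\gamma=\sum_j\gamma_j(x^{(j)})$. The \textbf{blow-up} $G^{[i]}$ has $G^{[i]}_J=G_J^M$ for $J\ni i$, acting in this way, and $G^{[i]}_J=G_J$ otherwise.

If $G$ is $\tau$-regular, then $G^{[i]}$ is $(\tau/M)$-regular. Indeed, an $\ell$-dimensional subspace of $G_J^M$ has some coordinate projection of dimension at least $\ell/M$, and we can set the other components of slot $i$ to zero.

Put $\eps=2^{-e-3}$, and let $\Omega$ and $\omega$ be as in Lemma \ref{reg}. For $\lambda\in M_E$, let $\kappa_G(\lambda)$ be the least weight $\omega(H)$ of a system $H$ killing $\lambda$ modulo $G$. Thus $\rk_G\leq\kappa_G\leq\Omega^e\rk_G$.

\begin{lemma}\label{krus}
There is a moderate $\tau_0$ with the following property. Let $G$ be $\tau_0$-regular with $G_E=0$, and let $k\geq\tau_0$. Let $\lambda=(\lambda_1,\dots,\lambda_M)\in M_E^M$ satisfy $\sum_j\lambda_j=0$ and $\kappa_G(\lambda_j)\leq k$ for all $j$. Then for some slot $i$,
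\[ \kappa_{G^{[i]}}(\widetilde\lambda)\leq(1-2\eps)Mk. \]
\end{lemma}

\begin{proof}
Let $H_j$ kill $\lambda_j$, with $\omega(H_j)\leq k$. Put $Q^0=\bigoplus_jH_j$ and $\omega_0=\omega(Q^0)\leq Mk$. Choose a type $I$ such that $t=\dim Q^0_I$ satisfies $\Omega^{|I|}t\geq8\eps\omega_0$. Let $Q=Q'\oplus Q''$ be given by Lemma \ref{reg}, so that
\[ \delta:=\df_\sigma(G\oplus Q)\leq2^{e+3}Mk/\tau_0. \]
For any slot $i$, the form $\widetilde\lambda$ is killed modulo $G^{[i]}$ by the following two families together:
\begin{itemize}
\item the forms $\widetilde\gamma$ with $\gamma\in Q^0_J=\bigoplus_j(H_j)_J$ and $J\ni i$;
\item the spaces $Q_J$ with $J\not\ni i$.
\end{itemize}
Their total weight is at most $(1+\eps)\omega_0$.

\smallskip\noindent\textbf{Case 1: $\dim Q'_I\leq t/2$.}
Choose $i\notin I$. Then the total weight is at most $(1+\eps)\omega_0-\Omega^{|I|}t/2\leq(1-3\eps)Mk$.

\smallskip\noindent\textbf{Case 2: $\dim Q'_I>t/2$.}
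Choose $i\in I$. Prune $G\oplus Q'\oplus Q''$. Let $B$ be the surviving part of $Q'_I$, let $G_1$ be the rest of the pruned system, and let $Y$ consist of the $\delta$ discarded forms. Thus $\dim B>t/2-\delta$.

Choose bases of the $Q^0_J$, extending a basis of $B$. Below, $\gamma$ runs through these bases and $\beta$ through the basis of $B$. Express each $\lambda_j$ in terms of $H_j$ and change basis. This gives forms $D_\gamma$, of type complementary to that of $\gamma$, such that
\[ 0=\sum_j\lambda_j\equiv\sum_\gamma\gamma D_\gamma\pmod{\langle G\rangle},\qquad\widetilde\lambda\equiv\sum_{\operatorname{type}(\gamma)\ni i}\widetilde\gamma D_\gamma. \]
The second congruence is modulo $G^{[i]}$ and the $Q_J$ with $J\not\ni i$.

Each $\gamma\notin B$ lies in $\langle G\oplus Q\rangle$. So $\gamma\equiv\sum_\beta A_{\beta\gamma}\beta$ modulo $\langle G_1\oplus Y\rangle$. Here $A_{\beta\gamma}=0$ unless the type $J$ of $\gamma$ contains $I$, in which case $A_{\beta\gamma}\in M_{J\setminus I}$. Put
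\[ D'_\beta=D_\beta+\sum_{\gamma\notin B}A_{\beta\gamma}D_\gamma. \]
Then $\sum_\beta\beta D'_\beta\in\langle G_1\oplus Y\rangle$, so this form has bias at least $p^{-\delta}$ with respect to $G_1$. By Corollary \ref{elim}\,a, $\sum_\beta u_\beta D'_\beta$ has rank at most $L(\delta+1)$ modulo $G_1|_{E\setminus I}$. None of the types of this last system contains $i$. Substitute $u_\beta=\widetilde\beta$, and use the identity
\[ \sum_{\operatorname{type}(\gamma)\ni i}\widetilde\gamma D_\gamma=\sum_\beta\widetilde\beta D'_\beta+\sum_{\substack{\gamma\notin B\\ \operatorname{type}(\gamma)\ni i}}\Bigl(\widetilde\gamma-\sum_\beta A_{\beta\gamma}\widetilde\beta\Bigr)D_\gamma. \]
It shows that we can drop the forms $\widetilde\beta$, provided we modify the other $\widetilde\gamma$ within their types and add $L(\delta+1)$ forms. The total weight is now at most
\[ (1-3\eps)Mk+\Omega^e\bigl(\delta+L(\delta+1)\bigr). \]
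For a large enough moderate $\tau_0$, the last term is at most $\eps Mk$.
\end{proof}

\begin{proof}[Proof of $(\mathrm C_e)$]
We use Lemma \ref{krus} and $(\mathrm B_e)$ with $N^2$ in place of $N$. Let $L_0$ be the resulting moderate factor in $(\mathrm B_e)$ for systems of order less than $e$.

Suppose that $G$ is $\tau$-regular and that $G_E$ has $p^h$ elements of rank at most $\rho$, where $h>\rho/K$. Let $0<\eta\leq\frac12$ be a parameter. We apply Theorem \ref{balls} to the seminorm $\rk_G$ on $G_E$, a space of dimension at most $N^e$. It gives a subspace $V\subset G_E$ of dimension $\ell\geq1$ such that
\[ S=\{\lambda\in V:\kappa_G(\lambda)\leq k\},\qquad k=K_0\eta^{-C_0}\ell, \]
has at least $p^{(1-\eta)\ell}$ elements. Here $C_0\geq1$ is a constant, and $K_0\geq 1$ is moderate and independent of $\eta$ and $\tau$. Replace $G_E$ by $V$.

Since $S\neq\{0\}$, we have $k>\tau$. We will choose $\eta$ with $1/\eta$ moderate, and then $\tau$. So we may assume that $\ell\geq e/\eta$. Then
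\[ \Delta:=\ell-\log_p\#S+e\leq2\eta\ell. \]

Fix an even constant $M\geq4C_0/\eps$. Since $S=-S$, the Cauchy--Schwarz inequality gives at least $(\#S)^Mp^{-\ell}$ tuples in $S^M$ with sum zero. For at least a fraction $1/e$ of them, Lemma \ref{krus} applied to $G_{<E}$ gives the same slot $i$. Pass to $G^{[i]}$, and replace its top space $V^M$ by the subspace of tuples with sum zero. The new parameters, with $S$ defined as before, satisfy
\[ \ell'=(M-1)\ell,\qquad k'=(1-2\eps)Mk\geq k,\qquad\Delta'\leq M\Delta. \]
So $k/\ell$ is multiplied by at most $1-\eps$, and $\Delta/\ell$ by at most $\exp(2/M)$.

Perform this operation $n=\lceil\eps^{-1}\log(8L_0K_0\eta^{-C_0})\rceil$ times. At the end,
\[ k/\ell\leq\frac1{8L_0},\qquad\Delta/\ell\leq2\eta\exp(2n/M)\leq6(8L_0K_0\eta)^{1/2}. \]
Choose $\eta$, with $1/\eta$ moderate, so that the last quantity is at most $1/(8L_0)$. Then $n=O(\log\log N)$, so $M^n$ is moderate. All slots therefore keep dimension at most $N^2$. For a large enough moderate $\tau$, all the systems that occur are sufficiently regular.

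Now regard $T(\lambda,x)=\lambda(x)$ as a form with an extra slot $\lambda\in V$. By Lemma \ref{pos}\,d,
\[ b_{G_{<E}}(T)=\EE_\lambda b_G(\lambda)\geq p^{-\Delta-k}. \]
By $(\mathrm B_e)$, the form $T$ is a sum of at most $\ell/4$ products modulo $\langle G_{<E}\rangle$. In each product, either one factor is a linear form in $\lambda$, or one factor has a type properly contained in $E$. The common kernel of the linear forms has dimension at least $3\ell/4$ and is killed by at most $\ell/4$ forms. This contradicts regularity.
\end{proof}

This completes the proof of Theorem \ref{ABC}.

\section{Zeros of Semistable Systems}\label{sec.diag}

\subsection{Equidistribution}
A \textbf{polynomial system} $F$ on $\F_p^N$ consists of spaces $F_1,\dots,F_d$, with a linear map from $F_j$ to the polynomials of degree at most $j$. We define $\nu_F$ as before. For $f$ of degree at most $j$, the form $f^\sharp(x_1,\dots,x_j)=\Delta_{x_1}\dotsm\Delta_{x_j}f$ is multilinear. Let $F^\sharp$ be the multilinear system that has $F_{|I|}$ in type $I$, acting through $f\mapsto f^\sharp$. We call $F$ $\tau$-regular if $F^\sharp$ is $\tau$-regular on $d$ slots.

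\begin{prop}\label{weyl}
Let $1\leq e\leq d$. Let $F$ be a sufficiently regular polynomial system with $F_j=0$ for $j\geq e$. If $f$ has degree at most $e$, then
\[ |\EE\,\chi(f)\nu_F|\leq Cp^{-\rk_{F^\sharp}(f^\sharp)/L}. \]
\end{prop}

\begin{proof}
The case $e=1$ is orthogonality of characters. Let $e\geq2$. For $h\in\F_p^N$, put $F^h_j=F_j\oplus\Delta_hF_{j+1}$ for $1\leq j<e$. Let $\nu_1(h)$ be the normalized indicator that the linear parts of $F_1$ vanish at $h$. It has mean $1$, and
\[ |\EE\,\chi(f)\nu_F|^2=\EE_h\,\nu_1(h)\,\EE_x\,\chi(\Delta_hf)\nu_{F^h}. \]
On $e-1$ slots, $(F^h)^\sharp$ is the system derived from $F^\sharp$ by substituting $h$ in the $e$th slot. Let $\delta(h)$ be its $\sigma$-defect, for a large moderate $\sigma$. Put
\[ \rho(h)=\min_{\mu\in F_{e-1}}\rk_{(F^h)^\sharp}\bigl(f^\sharp(\cdot,h)+\mu^\sharp\bigr). \]

Prune in the same way in all types of the same size. This gives a $\sigma$-regular polynomial subsystem $F'\subset F^h$ of codimension at most $\delta(h)$. Expand the discarded relations and $F'_{e-1}$ into characters. Apply the induction hypothesis to each term, and sum over $F'_{e-1}$ by \eqref{coset}. Ranks modulo $F'$ are at least ranks modulo $F^h$, so
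\[ |\EE_x\,\chi(\Delta_hf)\nu_{F^h}|\leq Cp^{\delta(h)-\rho(h)/L}. \]
We may take $L\geq2$. The Cauchy--Schwarz inequality, Lemma \ref{tail} and Jensen's inequality give
\[ |\EE\,\chi(f)\nu_F|^2\leq C\bigl(\EE_h\,\nu_1(h)p^{-\rho(h)}\bigr)^{1/L}. \]
Finally, by Lemma \ref{pos}\,d,
\[ \EE_h\,\nu_1(h)p^{-\rho(h)}\leq\EE_h\,\nu_1(h)\sum_{\mu\in F_{e-1}}b_{(F^h)^\sharp}\bigl(f^\sharp(\cdot,h)+\mu^\sharp\bigr)=b_{F^\sharp}(f^\sharp). \]
Now use \eqref{bias}.
\end{proof}

\begin{cor}\label{equi}
If $F$ is a sufficiently regular polynomial system, then $|\EE\,\nu_F-1|\leq\frac1{100}$.
\end{cor}

\begin{proof}
We have $\nu_F=1+\sum_e\sum_{0\neq f\in F_e}\chi(f)\nu_{F_1\oplus\dots\oplus F_{e-1}}$. By Proposition \ref{weyl} and \eqref{sum}, the error is at most $C/N$.
\end{proof}

\subsection{The Proof of Theorem \ref{smooth}}
\begin{proof}[Proof of Theorem \ref{smooth}]
We may assume that $N$ is large, since $C_1$ can be increased. For a form $f$ of degree $j$, we have $f^\sharp(x,\dots,x)=j!\,f(x)$. Since $p>d$, restriction to the diagonal shows that a $\sigma$-semistable system is $\sigma$-regular.

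The system $F\oplus\{x_1\}$ is $(\sigma-1)$-semistable. The system $F\oplus dF$ in the variables $(x,h)$, consisting of the forms $f(x)$ and $df_x(h)$, is $(\sigma/2)$-semistable. To see this, consider a subspace of $F_j\oplus dF_j$. If its projection to $F_j$ has at least half its dimension, set $h=0$. Otherwise, intersect it with $dF_j$, set $h=x$, and use Euler's identity.

So Corollary \ref{equi} applies to all three systems, with $2N$ in place of $N$. It gives
\[ \EE\,\nu_F\geq0.99,\qquad\EE\,\nu_F\one_{x_1=0}\leq1.01/p. \]
Also, $\EE_h\,\nu_{dF}(x,h)$ is the number $K(x)$ of $f\in\bigoplus F_j$ with $df_x=0$. So the singular zeros contribute at most $\EE\,\nu_F(K-1)\leq0.02$ to $\EE\,\nu_F$. As $0.99>1.01/p+0.02$, there is a nonsingular zero with $x_1\neq0$.
\end{proof}

\section{About Balls in Seminormed Spaces}\label{sec.balls}

\subsection{The Statement}
A \textbf{seminorm} on an $\F_p$-space $\Gamma$ is a function $\|\cdot\|:\Gamma\to[0,\infty)$ with $\|x+y\|\leq\|x\|+\|y\|$ and $\|ax\|\leq\|x\|$ for $a\in\F_p$.

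\begin{thm}\label{balls}
There is a constant $C_0=C_0(p)$ with the following property. Let $\Gamma$ be a seminormed space of dimension at most $n$, where $n\geq3$. Let $\rho>0$, and suppose that the ball $\{\|x\|\leq\rho\}$ has $p^h>1$ elements. Then for $0<\eta\leq\frac12$ there is a subspace of some dimension $\ell\geq1$ in which at least $p^{(1-\eta)\ell}$ elements have seminorm at most $(\eta^{-1}\log n)^{C_0}\rho\ell/h$.
\end{thm}

Entropy $\HH$ and mutual information $\II$ are taken to base $p$. For a $\Gamma$-valued random variable $X$, let $\|X\|$ be the largest seminorm on its support. The Ruzsa distance is
\[ \dd[X;Y]=\HH(X'-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y), \]
where $X',Y'$ are independent copies of $X,Y$. It satisfies the triangle inequality and $|\HH(X)-\HH(Y)|\leq2\dd[X;Y]$. We use two further facts.
\begin{itemize}
\item[(P)] There is $C_2=C_2(p)\geq1$ such that for every $X$ there is a subspace $V$ with $\dd[X;U_V]\leq C_2\dd[X;X]$, where $U_V$ is uniform on $V$ \cite[Thm.\ 1.3]{GGMT2}.
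\item[(S)] If $Z=X+Y$, then the average over $z$ of $\dd[(X|Z=z);(Y|Z=z)]$ is at most $3\II(X:Y)+2\HH(Z)-\HH(X)-\HH(Y)$ \cite[Lemma A.2]{GGMT1}.
\end{itemize}
Put $c_0=1/(16C_2)$.

\subsection{Finding a Variable of Small Doubling}
\begin{lemma}\label{doub}
In the setting of Theorem \ref{balls}, there is a random variable $X$ with
\[ \dd[X;X]<c_0\HH(X),\qquad\|X\|\leq(2\log n)^C\rho\,\HH(X)/h. \]
\end{lemma}

\begin{proof}
Let $\lambda>0$ be a parameter. It suffices to reach a contradiction, for some $\lambda\geq h\rho^{-1}(2\log n)^{-C}$, from the assumption that every $X$ satisfies
\begin{equation}\label{nosub}
c_0\HH(X)\leq\dd[X;X]+c_0\lambda\|X\|.
\end{equation}
For a tuple $\mathbf X=(X_i)_{i\in\F_p}$ of independent variables, put
\[ \|\mathbf X\|=\max_i\|X_i\|,\qquad\mathcal O(\mathbf X)=\HH(\mathbf X)-\HH\Bigl(\sum_iX_i\Bigr). \]
Consider the statement that every such tuple satisfies
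\begin{equation}\label{beta}
\mathcal O(\mathbf X)\leq\beta\,\HH(\mathbf X)+K\lambda\|\mathbf X\|.
\end{equation}
It holds for $(\beta,K)=(1,0)$. We show that if it holds for $(\beta,K)$, then it holds for $((1-c)\beta,C(K+1))$.

\smallskip\noindent\textbf{Step 1: Rows and columns.}
Take a $p\times p$ array of independent variables whose columns $\mathbf Y_1,\dots,\mathbf Y_p$ are permuted copies of $\mathbf X$. Let $\mathbf Q=(Q_j)$ be the column sums and $W$ the total sum. Put $\mathbf S_j=\mathbf Y_j+\dots+\mathbf Y_p$, so that $\mathbf S_1$ lists the row sums.

Apply \eqref{beta} to $\mathbf S_1$, and for $j<p$ to $\mathbf Y_j$ conditioned on each value of $\mathbf S_j$. All these tuples have independent entries. By the chain rule, their average entropies add up to $p\HH(\mathbf X)$. Their average values of $\mathcal O$ therefore add up to
\[ p\HH(\mathbf X)-\HH(W)-\sum_{j<p}\HH(Q_j|\mathbf S_j)=p\,\mathcal O(\mathbf X)+\HH(\mathbf Q|W)-\sum_{j<p}\HH(Q_j|\mathbf S_j). \]
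Moreover,
\[ \HH(\mathbf Q|\mathbf S_1)\geq\sum_{j<p}\HH(Q_j|\mathbf S_1,\mathbf Y_1,\dots,\mathbf Y_{j-1})=\sum_{j<p}\HH(Q_j|\mathbf S_j). \]
Hence
\begin{equation}\label{mi}
\II(\mathbf Q:\mathbf S_1|W)\leq D:=p\bigl(\beta\HH(\mathbf X)-\mathcal O(\mathbf X)\bigr)+2pK\lambda\|\mathbf X\|.
\end{equation}

\smallskip\noindent\textbf{Step 2: Three sums.}
For $i,j\in\F_p$, let $X_{ij}$ be independent copies of $X_i$, with sum $W$. Put
\[ Z_1=\sum iX_{ij},\qquad Z_2=\sum jX_{ij},\qquad Z_3=-\sum(i+j)X_{ij}. \]
Each line on which $j$ or $i+j$ is constant carries one copy of each $X_i$. So we can apply \eqref{mi} with rows and columns indexed by $(i,j)$, by $(i+j,j)$, and by $(i,i+j)$. It follows that the sum $\delta$ of the three quantities $\II(Z_a:Z_b|W)$, for $a<b$, is at most $3D$.

Since $Z_1+Z_2+Z_3=0$, any two of the $Z_a$ determine all three. So, conditionally on $W$, the bound in (S) for $Z_1,Z_2$ averages to $\delta$. By the triangle inequality, the variables $U=(Z_2|Z_3=z,W=w)$ have $\dd[U;U]\leq2\delta$ on average. Applying \eqref{nosub} to them gives
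\begin{equation}\label{up}
\HH(Z_2|W)\leq\HH(Z_2|Z_3,W)+\delta\leq3(1+2/c_0)D+p^2\lambda\|\mathbf X\|.
\end{equation}

\smallskip\noindent\textbf{Step 3: A lower bound.}
Put $Q_j=\sum_iX_{ij}$. Conditioning on the $Q_j$ with $j\neq0,1$ gives $\HH(Z_2|W)\geq\HH(Q_1|Q_0+Q_1)$. Fix $i$, and let $\mathbf X'$ be an independent copy of $\mathbf X$. The pair $(Q_0,Q_1)$ has the same law as
\[ \Bigl(X'_i+\sum_{k\neq i}X_k,\ X_i+\sum_{k\neq i}X'_k\Bigr). \]
Conditioning on $\mathbf X'$ shows that $\HH(Q_1|Q_0+Q_1)\geq\HH(X_i|\sum_kX_k)$. Summing over $i$ gives $p\,\HH(Z_2|W)\geq\mathcal O(\mathbf X)$.

Combine this with \eqref{up}. With $C'=3p^2(1+2/c_0)$, we get
\[ (1+C')\,\mathcal O(\mathbf X)\leq C'\beta\,\HH(\mathbf X)+C(K+1)\lambda\|\mathbf X\|. \]
This is the claimed improvement.

\smallskip\noindent\textbf{Step 4: Iterated sums.}
Put $J=\lceil\log_p4n\rceil$. After $O(\log 2J)$ improvements, \eqref{beta} holds with $\beta\leq1/(4J)$ and $1\leq K\leq(2\log n)^C$, where $K$ does not depend on $\lambda$. Take $\lambda=h/(4JK\rho)$.

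Let $p^jh_j$ be the entropy of the sum of $p^j$ independent uniform elements of the ball. Then $h_j\leq h_0=h$, and \eqref{beta} gives
\[ h_{j+1}\geq h_j-\beta h-K\lambda\rho\geq h_j-h/(2J). \]
So $h_J\geq h/2$. The ball contains a line, so $h\geq1$. But $h_J\leq n/p^J\leq\frac14$, a contradiction.
\end{proof}

\subsection{The Proof of Theorem \ref{balls}}
\begin{proof}[Proof of Theorem \ref{balls}]
Let $X$ be any random variable, put $\delta=\dd[X;X]$, and let $V$ be given by (P). Then $\dim V\leq\HH(X)+2C_2\delta$ and $\HH(X\bmod V)\leq2C_2\delta$. Condition $X$ on a suitable coset of $V$, and subtract a point of the resulting support. This gives a $V$-valued variable $Y$ with
\begin{equation}\label{pfr}
\|Y\|\leq2\|X\|,\qquad\HH(Y)\geq\HH(X)-2C_2\delta,\qquad\dim V-\HH(Y)\leq4C_2\delta.
\end{equation}
Call $\Delta=\dim V-\HH(Y)$ the deficiency of the pair $(V,Y)$. Starting with the $X$ of Lemma \ref{doub}, we obtain $\HH(Y)\geq\frac78\HH(X)$ and $\Delta\leq\frac14\HH(X)$.

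Now iterate as follows. If $\dd[Y;Y]\geq\Delta/(8C_2)$, replace $Y$ by the difference of two independent copies of $Y$. This multiplies $\Delta$ by at most $1-1/(8C_2)$ and does not decrease the entropy. Otherwise apply \eqref{pfr} to $Y$. This at least halves $\Delta$ and decreases the entropy by at most $\Delta/4$.

Each step at most doubles $\|Y\|$, and the total loss of entropy is at most $\frac18\HH(X)$. After $O(\log(1/\eta))$ steps we have
\[ \ell:=\dim V\geq\tfrac34\HH(X)>0,\qquad\Delta\leq\eta\ell,\qquad\|Y\|\leq\eta^{-C}\|X\|. \]
The support of $Y$ has at least $p^{\HH(Y)}\geq p^{(1-\eta)\ell}$ elements. The bound on $\|X\|$ in Lemma \ref{doub} completes the proof.
\end{proof}

\end{document}
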